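\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\UU{{\mathbb U}}
\def\SL{{\rm SL}}\def\Sel{{\rm Sel}}\def\Tr{{\rm Tr}}\def\disc{{\rm disc}}\def\height{{\rm ht}}
\def\cS{{\mathcal S}}\def\cX{{\mathcal X}}\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The boundedness of the average rank in families of\\ elliptic curves having four marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Fix any four distinct integers $\lambda_1,\dots,\lambda_4$, and let $F_4=F_4(\lambda_1,\dots,\lambda_4)$ be the family
\[
F_4=\{y^2=f(\lambda)\mid f\in\Z[\lambda]\text{ separable of degree }4,\ f(\lambda_i)=y_i^2\text{ with }y_1,\dots,y_4\in\Z_{>0}\}.
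\]
Each of these curves is isomorphic to its Jacobian $E_f$, which has four marked points $P_i=(\lambda_i,y_i)-(\lambda_i,-y_i)$. Conversely, every elliptic curve over $\Q$ with four rational points $S_1,\dots,S_4$ in general position occurs in such a family: map it to the line by $|O+S_4|$, and take the $\lambda_i$ to be the images of $O,S_1,S_2,S_3$ in a suitable coordinate.

Let the {\em height} $\height(f)$ be the square root of the largest absolute value of a coefficient of $f$. Since $f$ is determined by the $y_i$ and its leading coefficient, there are $\asymp H^6$ curves in $F_4$ of height at most $H$. Their discriminants are $O(H^{12})$. There are $\asymp H^{10}$ elliptic curves of comparable naive height, so the family is very thin. We prove the following.

\begin{theorem}\label{main}
When the curves in $F_4$ are ordered by height, the average size of the $2$-Selmer group is bounded:
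\[
\sum_{f\in F_4,\ \height(f)\le H}\#\Sel_2(E_f)\ll_{\lambda_1,\dots,\lambda_4}H^6 .
\]
\end{theorem}

We show in \S\ref{sec:indep} that the marked points are almost always independent. Hence:

\begin{theorem}\label{rank}
When the curves in $F_4$ are ordered by height, $100\%$ have rank at least $4$, and the average rank is bounded. The proportion having rank at least $r$ is $O(2^{-r})$, and the $2$-torsion subgroup of the Tate--Shafarevich group has bounded average size.
\end{theorem}

Both theorems are unconditional, and they pass to any subfamily of positive lower density.

Bhargava and Shankar \cite{BS} showed that the $2$-Selmer group has average size $3$ in the family of all elliptic curves. Bhargava and Ho \cite{BH} obtained the upper bounds $6$ and $12$ for curves with one and two marked points. These proofs count orbits in coregular representations, and the known supply of such representations ends at generic rank $2$. This is so even for the ADE families of higher genus treated by Laga \cite{La}. Certain thinner families have been reached by counting orbits on invariant subvarieties \cite{Al,SSS}.

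Koymans and Smith \cite{KS} conjecture the order of magnitude of Selmer moments in every geometric family. They prove their conjecture when the torsion module is constant in the family, which is not the case in $F_4$ (see \S\ref{sec:indep}). For general families, bounds on the average rank rest on the Riemann hypothesis and the Birch--Swinnerton-Dyer conjecture; see, e.g., \cite{Si}. To our knowledge, the literature contains no unconditional bound for a family of generic rank greater than $2$ whose $2$-torsion is geometrically irreducible.

We stress two things that are not proved here. The heuristics of Poonen and Rains \cite{PR} predict that the average in Theorem~\ref{main} is $48$, and we obtain only its finiteness. Also, the $\lambda_i$ are arbitrary but fixed, and we do not average over their cross-ratio.

\subsection*{Method of proof}

A Selmer element gives a pencil $Q_\lambda$ of quaternary quadratic forms with determinant $f(\lambda)$, as in \cite{Bh2,BGW}. Membership in $F_4$ says that four members of the pencil have square determinant. We have no way to impose these four quartic conditions on a count of lattice points. Instead we use them to build a new lattice.

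Three of the four forms embed in the unimodular lattice $(M_2(\Z),\det)$. The fourth has a rational isotropic plane $\ell$. Restricting the three embeddings to $\ell$ gives three $2\times2\times2$ cubes in the sense of Bhargava \cite{Bh1}, which share one binary quadratic form $b$ up to fixed scalars. These cubes determine a quadratic lattice $M$ of signature $(4,4)$, and {\em the whole pencil is recovered from an isotropic plane $\Pi$ in $M$}.

Typically $a=\disc(b)$ has size $H^2$, and $\Pi$ has bounded covolume. The cubes amount roughly to four ideal classes in $\Q(\sqrt a)$, so there are about $H^2\cdot H^4$ choices for them. This is exactly the size of $F_4$. Heuristically, with $r$ marked points one compares $H^{2+r}$ with $H^{10-r}$, so $r=4$ is the last case that such a count can reach.

Because there is no room to spare, most of the work goes into the skew lattices. We develop a reduction theory in which the Selmer element may be translated by marked points. It bounds the number of planes $\Pi$ with exactly the critical exponent. We then gain a small power by showing that $M$ rarely has a short vector.

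Fibering a Selmer count over a large auxiliary integer $a$ is an idea of Bhargava, Shankar, and Swaminathan \cite{BSS}. The appearance of ideal classes is in the spirit of Buell's pairing \cite{Bu}. Planes in quaternary lattices and their associated ideal classes are studied in \cite{AEW}. Bounding the mass of torus orbits in the cusp by counting short vectors is as in \cite{ELMV}. The construction in Proposition~\ref{adm}(b) is modelled on middle convolution \cite{Ka}.

\section{Outline of proof}

The argument has the following steps.
\begin{enumerate}
\item[(1)] We attach to Selmer elements rational pencils (\S\ref{sec:par}), and then integral ones (\S\ref{sec:int}).
\item[(2)] We choose a reduced pair consisting of a pencil and a plane $\ell$, of covolume $R$ say. We construct $M$ and $\Pi$, and show that $\Pi$ is {\em admissible} (\S\ref{sec:red}). The covolume of $\Pi$ is at most about $J=H/R$.
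\item[(3)] We show that any $M$ has $O(J^{6+\eps})$ admissible planes, with a power saving unless $M$ has a short vector (\S\ref{sec:planes}).
\item[(4)] We show that the triples of cubes with nonsquare $a$ have total mass $O(R^6)$ (\S\ref{sec:cubes}), and that short vectors are rare (\S\ref{sec:cusp}).
\item[(5)] We sum over $R$, treating square $a$ separately (\S\ref{sec:proof}).
\end{enumerate}

Implied constants may depend on the $\lambda_i$, on $\eps$, and on a constant $\kappa\ge1000$ chosen in \S\ref{sec:proof}. Exponents denoted $c$ and $C$ are positive and absolute, and may change from line to line.

For a quadratic form $Q$ we put $Q(x,y)=Q(x+y)-Q(x)-Q(y)$, and $\det Q$ is the determinant of this bilinear form. We write $\|F\|$ for the covolume of a Euclidean lattice $F$. Sublattices and torsion-free quotients carry the induced norms. ``Isotropic'' means totally isotropic.

Put $\pi(\lambda)=\prod(\lambda-\lambda_i)$, $N=\prod_{i<j}(\lambda_i-\lambda_j)$, $c_i=N/\pi'(\lambda_i)\in\Z$, and $m_j=\lambda_j-\lambda_4$. Then
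\begin{equation}\label{lagrange}
\sum_i c_i\lambda_i^k=0\quad(0\le k\le2),\qquad
\sum_i\frac{c_i\lambda_i^k}{\lambda-\lambda_i}=\frac{N\lambda^k}{\pi(\lambda)}\quad(0\le k\le3).
\end{equation}

\section{Parametrization of Selmer elements}\label{sec:par}

Let $f\in F_4$ and $L=\Q[\lambda]/(f)=\Q[\theta]$. Let $k$ be $\Q$ or a completion of $\Q$, and put $L_k=L\otimes k$. A {\em pencil for $f$} over $k$ is a four-dimensional space with quadratic forms $Q_\lambda=\lambda A-B$ such that $\det Q_\lambda\in k^{\times2}f(\lambda)$. We write $Q_i=Q_{\lambda_i}$.

Let $\theta$ act as $A^{-1}B$. This identifies the space with $L_k$, and then $Q_\lambda(x,y)=\Tr(\alpha(\lambda-\theta)xy)$ for some $\alpha\in L_k^\times$. The {\em class} of the pencil is
\[
\delta=\alpha f'(\theta)\in L_k^\times/k^\times L_k^{\times2}.
\]
It determines the pencil up to isomorphism and scaling.

\begin{lemma}\label{class}
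Let $\beta(\lambda)$ be the determinant of the restriction of $Q_\lambda$ to a hyperplane. Then $\beta\ne0$. The element $\beta(\theta)$ is a unit if and only if the hyperplane contains no eigenvector of $\theta$ over $\bar k$, and in that case it represents $\delta$.
\end{lemma}
\begin{proof}
Let the hyperplane be $\Tr(\gamma x)=0$, with $\gamma\neq 0$. Up to a factor in $k^\times$, we have $\beta(\lambda)=f(\lambda)\Tr\bigl(\gamma^2\alpha^{-1}(\lambda-\theta)^{-1}\bigr)$. Thus $\beta(\theta)=f'(\theta)\gamma^2/\alpha$.
\end{proof}

Let $\cS(f)$ be the set of $\delta\in L^\times/\Q^\times L^{\times2}$ that at every place $v$ are represented by $\lambda_v-\theta$, for some $\lambda_v\in\Q_v$ with $f(\lambda_v)\in\Q_v^{\times2}$. This is the fake $2$-Selmer set of \cite{BrS}. It is standard that
\begin{equation}\label{fake}
\#\Sel_2(E_f)\le2\,\#\cS(f).
\end{equation}
Indeed, $E_f[2]$ has index $2$ in $\mu_2(L\otimes\bar\Q)/\mu_2$, so the induced map on $H^1$ has kernel of order at most $2$. By \cite{PS}, this map sends Selmer elements into $L^\times/\Q^\times L^{\times2}$. It sends the local class of $(\lambda_v,y_v)-(\lambda_4,y_4)$ to $(\lambda_v-\theta)(\lambda_4-\theta)$.

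Call $\delta$ {\em reducible} if it lies in the group generated by the four elements $\lambda_i-\theta$, and {\em irreducible} otherwise. There are at most $16$ reducible classes for each $f$.

Now let $\ell$ be a plane, with a given basis, on which $Q_4$ vanishes. Put $b=A|_\ell$, $a=\disc(b)=-\det b$, and $\mu=\lambda-\lambda_4$. For a vector $x$, let $s=A(x,\cdot)|_\ell$ and $s_0=Q_4(x,\cdot)|_\ell$. The Gram determinant of $Q_\lambda$ on the basis of $\ell$ together with $x$ equals $\mu\,q(\lambda,x)$, where
\begin{equation}\label{q}
q(\lambda,x)=-2a\mu\bigl(\mu A(x)+Q_4(x)\bigr)-2b^*(\mu s+s_0),\qquad b^*(s_1,s_2):=b(s_2,-s_1).
\end{equation}
This has degree at most $2$ in $\lambda$, and it is a binary quadratic form in $x$ modulo $\ell$.

\begin{lemma}\label{irred}
Suppose that the pencil is defined over $\Q$ and that its class $\delta$ is irreducible.
\begin{enumerate}
\item[\rm(a)] We have $a\ne0$, and $q(\lambda,\cdot)$ has discriminant $4a\det Q_\lambda$.
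\item[\rm(b)] No two of the four forms $q(\lambda_i,\cdot)$ have a common rational linear factor.
\item[\rm(c)] For general $x$, the element $(\lambda_4-\theta)q(\theta,x)$ represents $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $w\ne0$ lies in the radical of $b$. Its orthogonal complement for $Q_4$ has a basis $w,w',u$ with $w'\in\ell$. For this hyperplane, $\beta=-\mu^3A(w,u)^2A(w',w')$. So $\delta$ is reducible by Lemma~\ref{class}, a contradiction. Hence $a\neq0$. The matrix of $q(\lambda,\cdot)$ is $-a\mu$ times the Schur complement of $Q_\lambda|_\ell$, which gives the discriminant.

If $q(\lambda_i,x)=q(\lambda_j,x)=0$ with $x\notin\ell$, then the hyperplane $\ell+\Q x$ has $\beta$ proportional to $\mu(\lambda-\lambda_i)(\lambda-\lambda_j)$. Again $\delta$ is reducible.

Finally, $Q_4$ vanishes on no eigenvector of $\theta$. So $\ell$ contains none, and neither does a general hyperplane through $\ell$.
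\end{proof}

\section{Integral representatives for Selmer elements}\label{sec:int}

A {\em model} of $\delta$ is a Euclidean lattice $W$ of rank $4$, with a pencil for $f$ of class $\delta$, such that:
\begin{itemize}
\item $A$ and $B$ are integer-valued on $W$, and $|A(w)|,|B(w)|\le|w|^2$;
\item each $Q_i$ is split over $\Q$.
\end{itemize}
It is enough that $A$ and $B$ have bounded denominators and bounded norms. Rescaling the pencil and the norm then gives a model, and changes covolumes by bounded factors.

\begin{proposition}\label{model}
If $\height(f)\le H$, then every $\delta\in\cS(f)$ has a model with $\|W\|\ll H$.
\end{proposition}
\begin{proof}
Regard $f$ as a binary form. At a prime $p$, choose coordinates $(s,t)$ over $\Z_p$ such that $t$ vanishes at $\lambda_p$. Then $f=y^2s^4+f_1s^3t+f_2s^2t^2+f_3st^3+f_4t^4$ with $y,f_i\in\Z_p$. The matrix
\begin{equation}\label{matrix}
\begin{pmatrix}0&t&s&0\\ t&f_1s+f_2t&0&ys\\ s&0&f_3s+f_4t&0\\ 0&ys&0&-t\end{pmatrix}
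\end{equation}
(cf.\ \cite{Bh2}) has determinant $f$. Deleting its third row and column leaves determinant $t^3$, so its class is $\delta$ by Lemma~\ref{class}. Over $\R$, apply the same construction to $f/H^2$ in orthonormal coordinates $(s,t)$. This gives a pencil of class $\delta$ with bounded coefficients.

The global pencil $\Tr(\delta f'(\theta)^{-1}(\lambda-\theta)xy)$ is isomorphic at each place $v$ to a multiple $r_v$ of \eqref{matrix}. For almost all $p$ it is integral on $\Z_p[\theta]$, with determinant a unit times $f$. At these $p$ we use that lattice. Scale the pencil by a rational number supported on the remaining primes, so that their $r_p$ become units, and at those primes use the lattice of \eqref{matrix}.

The resulting global lattice $W$ has integral Gram matrices, with determinant exactly $f$. We may take $r_\infty=\pm1$. In the Euclidean norm given by the real matrix \eqref{matrix}, comparing determinants shows that $\|W\|=H$.

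Each $Q_i$ has square determinant, and it represents zero everywhere locally by \eqref{matrix}. Hence it is split.
\end{proof}

\section{Reduction theory}\label{sec:red}

\subsection{Balanced lattices}

Call a Euclidean lattice $M$ of rank $2n\le16$ {\em balanced} if $\|M\|\ll1$ and it carries an integral quadratic form $\phi$, nondegenerate and split over $\Q$, with $|\phi(x)|\ll|x|^2$. Then $\det\phi\ll1$ and $\|M\|\asymp1$, and all singular values of $\phi$ are $\asymp1$.

Thus $M$ has bounded index in a sum of $n$ hyperbolic planes over $\Z$, and its norm is comparable to a majorant of $\phi$. By reduction theory for the split orthogonal group \cite{Bo}, this overlattice has a basis $e_1,\dots,e_n,e_1^*,\dots,e_n^*$ such that, for $x=\sum(p_ie_i+r_ie_i^*)$,
\begin{equation}\label{siegel}
\phi(x)=\sum p_ir_i,\qquad |x|\asymp\max_i\{t_i|p_i|,\,|r_i|/t_i\},\qquad 0<t_1\ll\dots\ll t_n\ll1 .
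\end{equation}
In particular, $M$ has an isotropic sublattice of rank $n$ and covolume $\ll1$.

If $F\subset M$ is primitive and isotropic, then $\phi$ identifies $F^\perp$ with a sublattice of bounded index in the dual of $M/F$. So $\|F^\perp\|\asymp\|F\|$, and $F^\perp/F$ is balanced.

A {\em line} in a model $W$ is a primitive sublattice of rank $2$ on which some $Q_i$ vanishes.

\begin{lemma}\label{line}
Let $W$ be a model and $U$ a balanced lattice of rank $4$. Suppose that $W\to U$ has norm $\ll1$ and pulls the form on $U$ back to a nonzero multiple of $Q_i$. Then the preimage $\ell$ of a primitive isotropic plane $F\subset U$ is a line with $\|\ell\|\ll\|F\|\,\|W\|$.
\end{lemma}
\begin{proof}
The injection $W/\ell\to U/F$ has bounded norm, so $\|W\|/\|\ell\|\gg\|U\|/\|F\|$.
\end{proof}

For a model $W$, choose a maximal integral lattice $U_i\supset W$ for $Q_i$. Since $Q_i$ is split, $U_i\cong(M_2(\Z),\det)$. Give $U_i$ the majorant norm defined by the absolute value of the symmetric operator of $Q_i$. Then $\|U_i\|=1$, the lattice $U_i$ is balanced, and $W\to U_i$ has norm $\ll1$. By Lemma~\ref{line}, $W$ has a line of covolume $\ll\|W\|$.

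\subsection{Reduced pairs}

Let $\height(f)\le H$, let $\delta\in\cS(f)$ be irreducible, and put $\delta'=\delta\pi(\theta)$. Consider all pairs $(W,\ell)$ in which $W$ is a model of $\delta$ or of $\delta'$ and $\ell$ is a line in $W$. We have $\|W\|\gg1$ and $\|\ell\|\gg1$, because $\det Q_i$ and $a$ are nonzero integers.

Choose a pair for which $\|\ell\|\,\|W\|^\kappa$ is at most twice its infimum, and call it {\em reduced}. Put $R=\|\ell\|$ and $V=\|W\|$. After relabelling, $Q_4$ vanishes on $\ell$. For any other pair $(W',\ell')$,
\begin{equation}\label{min}
\|W'\|\ll V\ \Longrightarrow\ \|\ell'\|\gg R,\qquad\qquad \|\ell'\|\ll R\ \Longrightarrow\ \|W'\|\gg V.
\end{equation}
In particular $R\ll V$. Proposition~\ref{model} gives $RV^\kappa\ll H^{1+\kappa}$. Therefore
\begin{equation}\label{sizes}
1\ll R\ll H,\qquad V/R\ll J:=(H/R)^{1+1/\kappa}.
\end{equation}

On $U_1\oplus\dots\oplus U_4$ define
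\[
\phi_\lambda(u)=\sum_i c_i(\lambda-\lambda_i)Q_i(u_i).
\]
By \eqref{lagrange}, every $\phi_\lambda$ vanishes on the diagonal copy of $W$. The form $\phi=\phi_{\lambda_4}$ makes $\UU=U_1\oplus U_2\oplus U_3$ a balanced lattice. Let $\tilde\ell\subset\tilde W$ be the saturations of $\ell\subset W$ in $\UU$, and put
\[
M=\tilde\ell^\perp/\tilde\ell,\qquad\Pi=\tilde W/\tilde\ell .
\]
Then $M$ is balanced of rank $8$, and $\Pi$ is a primitive isotropic plane in $M$.

The forms $A$ and $B$ are fixed linear combinations of $Q_1$ and $Q_2$. So $\tilde W$, with the norm of $\UU$, is a model after rescaling. We have $\|\tilde W\|\ll V$ and $\|\tilde\ell\|\ll R$. By \eqref{min}, $\|\tilde W\|\asymp V$, $\|\tilde\ell\|\asymp R$, and $\|\Pi\|\asymp V/R$.

\begin{proposition}\label{adm}
{\rm(a)} Every nonzero vector of $\Pi$, or of $W/\ell$, has length $\gg1$.

{\rm(b)} Every primitive isotropic sublattice of $M$ containing $\Pi$ has covolume $\gg1$.
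\end{proposition}
\begin{proof}
(a) Let $x\in W/\ell$ be primitive. The preimage of $\Z x$ has rank $3$ and covolume $R|x|$. On it, $Q_4$ is the product of the coordinate of $x$, which has norm $1/|x|$, and a nonzero integral linear form, which must then have norm $\ll|x|$. The kernel of the second form is a line of covolume $\ll R|x|^2$. Now apply \eqref{min}. The same argument applies to $\tilde W$.

(b) Let $W^\dagger\subset\UU\oplus U_4$ consist of the vectors orthogonal to $W$ for every $\phi_\lambda$. It is the kernel of a map $\UU\oplus U_4\to W^*\oplus W^*$ that has bounded norm and finite cokernel. So $W^\dagger$ has rank $8$ and $\|W^\dagger\|\ll V^2$.

The saturation $\hat W$ of $W$ in $\UU\oplus U_4$ projects injectively to $\tilde W$, so $\|\hat W\|\gg V$. Hence $W'=W^\dagger/\hat W$ has covolume $\ll V$. The forms $\phi_\lambda$ induce on $W'$ an integral pencil of bounded norm.

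We compute this pencil over $\Q$. For $w\in W\otimes\Q$, put $u_i=\pi(\theta)(\lambda_i-\theta)^{-1}w$. The functional $Q_i(u_i,\cdot)$ does not depend on $i$, so $u\in W^\dagger\otimes\Q$. By \eqref{lagrange},
\[
\phi_\lambda(u,u)=-N\,Q_\lambda(\pi(\theta)w,w).
\]
This pencil is nondegenerate, so these vectors $u$ map onto $W'\otimes\Q$. The norm of $\pi(\theta)$ is $\prod f(\lambda_i)$ divided by a fourth power, and hence is a square. Thus $W'$ carries a pencil for $f$ of class $\delta'$.

Forgetting $u_4$ gives a map $W'\to\tilde W^\perp/\tilde W=\Pi^\perp/\Pi$. It has norm at most $1$ and preserves $\phi$. So $\phi_{\lambda_4}$ is split on $W'$, and by symmetry so is each $\phi_{\lambda_i}$. Therefore $W'$ is a model after rescaling.

Let $F\supset\Pi$ be primitive and isotropic of rank $4$. Lemma~\ref{line} gives a line in $W'$ of covolume $\ll\|F/\Pi\|\,V\asymp\|F\|R$. By \eqref{min}, $\|F\|\gg1$. If $F$ has smaller rank, then since $F^\perp/F$ is balanced, $F$ lies in an isotropic lattice of rank $4$ and covolume $\ll\|F\|$.
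\end{proof}

Call a primitive isotropic plane in a balanced lattice of rank $8$ {\em admissible} if it has properties (a) and (b), with fixed implied constants.

\section{Counting admissible planes}\label{sec:planes}

\begin{lemma}\label{quadric}
Let $M$ be balanced of rank $2n\ge4$, and let $X\gg1$. Let $S$ be a set of nonzero isotropic vectors of length $\ll X$. Suppose that, for $2\le j\le n$, every primitive isotropic sublattice of rank $j$ that meets $S$ has covolume $\gg\gamma_j$. Then
\[
\#S\ll X^\eps\Bigl(X^{2n-2}+\sum_{j=2}^nX^{2n-j}/\gamma_j\Bigr).
\]
\end{lemma}
\begin{proof}
Use the coordinates \eqref{siegel}, so that $p_i\ll X/t_i$ and $r_i\ll Xt_i$. Put $\Delta_k=t_1\cdots t_k$. Sort the vectors $x\in S$ by the largest $k$ with $r_1=\dots=r_k=0$.

Suppose $k\ge n-1$. Then $x$ lies in $\langle e_1,\dots,e_n\rangle$, or it lies in $\langle e_1,\dots,e_{n-1},e_n^*\rangle$ and has $r_n\ne0$. In each case the basis vectors have length $\ll X$, and there are $\ll X^n/\gamma_n$ such $x$.

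Suppose $k\le n-2$. Since $r_{k+1}\ne0$, we have $Xt_i\gg1$ for all $i>k$. So each pair $(p_i,r_i)$ with $i>k$ has $O(X^2)$ possible values. We claim that $\sum_{i>k}p_ir_i=0$ has $O(X^{2(n-k)-2+\eps})$ solutions.
\begin{itemize}
\item If $p_{k+1}\ne0$, choose the pairs with $i>k+1$ and use the divisor bound.
\item If $p_{k+1}=0$, choose the pairs with $i>k+2$. This leaves $O(X/t_{k+2})$ choices for $(p_{k+2},r_{k+2})$ and $O(Xt_{k+1})$ choices for $r_{k+1}$.
\end{itemize}
This proves the claim. There are $O(X^k/\Delta_k)$ choices for $p_1,\dots,p_k$. If $k\ge1$, then $e_1,\dots,e_k,x$ span an isotropic lattice of covolume $\ll\Delta_kX$, so $1/\Delta_k\ll X/\gamma_{k+1}$. The lemma follows.
\end{proof}

\begin{proposition}\label{planes}
Let $M$ be balanced of rank $8$, and let $J\gg1$. The number of admissible planes of covolume $\ll J$ is $O(J^{6+\eps})$. If $M$ has no nonzero vector shorter than $\rho\le1$, this number is $O(J^{11/2+\eps}\rho^{-4})$.
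\end{proposition}
\begin{proof}
Let $x_1,x_2$ be a reduced basis of $\Pi$. We may suppose that $|x_1|\asymp X$ and $|x_2|\asymp Y$, for powers of two $X,Y$ with $1\ll X\le Y$ and $XY\ll J$.

Given $x_1$, the plane is determined by the image of $x_2$ in the balanced lattice $x_1^\perp/\Z x_1$. Every isotropic sublattice containing this image has covolume $\gg1/X$, by property (b). Lemma~\ref{quadric} with $n=3$ gives $O(XY^{4+\eps})$ choices.

To count the vectors $x_1$, let $F\ni x_1$ be primitive and isotropic. If $F\perp x_2$, then $F+\Pi$ is isotropic, and its saturation has covolume $\ll Y\|F\|$. Hence $\|F\|\gg1/Y$. Otherwise $F_0=F\cap x_2^\perp$ has $\|F_0\|\ll Y\|F\|$, and the previous case gives $\|F\|\gg1/Y^2$. If moreover $F$ has rank $2$, then $F_0=\Z x_1$, and so $\|F\|\gg1/Y$.

Lemma~\ref{quadric} with $n=4$, $\gamma_2=Y^{-1}$, and $\gamma_3=\gamma_4=Y^{-2}$ now gives $O(X^\eps(X^6Y+X^5Y^2))$ choices for $x_1$. The total is
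\[
\ll J^\eps(X^7Y^5+X^6Y^6)\ll J^{6+\eps}.
\]
Under the additional hypothesis we may instead take every $\gamma_j=\rho^4$ when counting $x_1$. The total is then $\ll J^\eps X^7Y^4\rho^{-4}\ll J^{11/2+\eps}\rho^{-4}$.
\end{proof}

\section{Counting triples of cubes}\label{sec:cubes}

Let $U=(M_2(\Z),\det)$. A {\em triple} $\iota=(\iota_1,\iota_2,\iota_3)$ consists of linear maps $\iota_j:\Z^2\to U$ with $\det\circ\,\iota_j=m_jb$, for one integral binary form $b$ of discriminant $a\ne0$.

Let $G=\SL_2(\R)^7$ and $\Gamma=\SL_2(\Z)^7$. An element $g=(g_0,g_1,g_1',g_2,g_2',g_3,g_3')$ acts by
\[
(g\iota)_j(w)=g_j\,\iota_j(g_0^{-1}w)\,g_j'^{-1}.
\]
It also gives $\UU=U^3$ the norm $|gu|$, where $|\cdot|$ is the Frobenius norm. The image of $\iota$ is isotropic for $\phi(u)=-\sum c_jm_j\det u_j$. If $\tilde\ell$ is its saturation, we obtain a balanced lattice $M(\iota,g)=\tilde\ell^\perp/\tilde\ell$.

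For a power of two $R\ge1$, let $\cX_R$ be the set of pairs $(\iota,g)$ with $|g\iota|\le C_0\sqrt R$, where $C_0$ is a large constant. On $\cX_R$ we have $a\ll R^2$. The {\em mass} of a $\Gamma$-invariant subset $\mathcal Y\subset\cX_R$ is
\[
\int_{G/\Gamma}\#\{\iota:(\iota,g)\in\mathcal Y\}\,dg .
\]

For nonsquare $a$, write $a=a^\flat k^2$ with $a^\flat$ fundamental, and put $L(a)=L(1,\chi_{a^\flat})$. We use two facts from \cite[Theorem~2 and Proposition~2.2]{GS}. First, every fixed positive moment of $L(1,\chi_d)$ over fundamental discriminants $|d|\le D$ is bounded. Second, $L(1,\chi_d)\asymp\prod_{p\le\sqrt D}(1+\chi_d(p)/p)$ for all but $O(D^{1/4})$ of these $d$.

\begin{proposition}\label{mass}
{\rm(a)} For any set $\mathcal A$ of nonsquare integers, the part of $\cX_R$ with $a\in\mathcal A$ has mass $O(R^5\sqrt{\#\mathcal A})$. In particular, the part with $a$ nonsquare has mass $O(R^6)$.

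{\rm(b)} Let $R\ll H$. Consider the part of $\cX_R$ on which $a$ is a square and all nonzero vectors of $g_0\Z^2$ and of each $g_j'\Z^2$ have length $\gg H^{-3}$. It has mass $O(R^5H^\eps)$.
\end{proposition}
\begin{proof}
Let $\nu_D(P)$ be the integral over $h\in\SL_2(\R)/\SL_2(\Z)$ of the number of integral binary forms $b'$ of discriminant $D$ with $|b'\circ h^{-1}|\le P$. It vanishes unless $P\gg\sqrt{|D|}$. For nonsquare $D=D^\flat k^2$, unfolding and Dirichlet's class number formula give
\begin{equation}\label{nu}
\nu_D(P)\ll P\sum_{e\mid k}e^{-1}L(1,\chi_{D/e^2})\ll Pk^\eps L(D).
\end{equation}

Fix $b$ and $g_0$. Let $I_j$ be the integral over $(g_j,g_j')$ of the number of possible $\iota_j$. Write $\iota_j$ as a pair of matrices $(\mathbf x,\mathbf y)$, and put $b'(v)=\det(\mathbf xv,\mathbf yv)$. This form has discriminant $m_j^2a$.

The six minors of the $2\times4$ matrix $(\mathbf x\,|\,\mathbf y)$ determine, and are determined by, the coefficients of $m_jb$ and $b'$. Their greatest common divisor $d$ divides both forms. At most $\sigma_1(d)$ left $\SL_2(\Z)$-orbits of integer matrices have these minors. For each such matrix, the set of permitted $g_j\in\SL_2(\R)$ has volume $\ll R/|b'\circ g_j'^{-1}|$, and it is empty unless $|b'\circ g_j'^{-1}|\ll R$. Summing dyadically over the size of $b'\circ g_j'^{-1}$, and applying \eqref{nu} to $b'/d$, we get
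\begin{equation}\label{Ij}
I_j\ll R\,k^\eps L(a)\log(2+R^2/|a|).
\end{equation}

By \eqref{nu} again, the mass for a given $a$ is $O(R^4k^\eps L(a)^4\log^3(2+R^2/|a|))$. The sum of the squares of these bounds over $a\ll R^2$ is $O(R^{10})$, by the eighth moment of $L(1,\chi_d)$. The Cauchy--Schwarz inequality gives (a).

For (b), let $D\ne0$ be a square, and truncate the integral defining $\nu_D$ as indicated. At height $t$ in the cusp, the measure is $dt/t^2$, with $1\ll t\ll H^6$. The three coefficients of $b'$ are $O(P/t)$, $O(P)$, and $O(Pt)$. There are $O(P^{1+\eps})$ forms with nonzero outer coefficients, and $O(Pt)$ others. So \eqref{nu} is replaced by $\nu_D(P)\ll PH^\eps$. The same argument gives mass $O(R^4H^\eps)$ for each of the $O(R)$ squares $a$.
\end{proof}

\section{Cutting off the cusp}\label{sec:cusp}

\begin{proposition}\label{tail}
There is an absolute constant $c_0>0$ with the following property. For $0<\rho\le1$, the part of $\cX_R$ on which $a$ is nonsquare and $M(\iota,g)$ has a nonzero vector shorter than $\rho$ has mass $O(\rho^{c_0}R^6)$.
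\end{proposition}

It is essential that no power of $\log R$ is lost here, so we must keep track of multiplicative weights. Fix a nonsquare $a=a^\flat k^2$. Let $a_0$ be the product of the odd primes that divide $a$ exactly once, so that $a_0\gg|a|/k^3$. Call $p$ {\em good} if $p\nmid2aN$. Define a multiplicative function $\omega_a$, with $\omega_a(-n)=\omega_a(n)$, by
\[
\omega_a(p)=1+\chi_a(p)\quad\text{for good }p,\qquad\omega_a(p^v)=(v+1)^3\quad\text{in all other cases}.
\]

\subsection{Two arithmetic estimates}

\begin{lemma}\label{ternary}
Let $T$ be an integral ternary form of determinant $m_jn\ne0$ that has a binary sublattice of discriminant $m_j^2a$. Then there are $O(k^5\omega_a(n))$ orbits of $\SL_2(\Z)^2$ on the embeddings of $T$ in $U$.
\end{lemma}
\begin{proof}
By Witt's theorem, it suffices to fix one embedding in $M_2(\Q)$ and count the maximal lattices containing it. We do so at each prime $p$. The maximal lattices are ${\rm Hom}(\Lambda,\Lambda')$, where $\Lambda,\Lambda'\subset\Q_p^2$ are lattices of equal covolume, taken up to simultaneous scaling.

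Let $\mathbf x,\mathbf y$ be a $\Z_p$-basis of the binary sublattice, with $\det\mathbf x$ of least possible valuation. Put $i=v_p(m_jk)$ and $v=v_p(m_jn)$, and let a bar denote the adjugate.

The element $\bar{\mathbf x}\mathbf y$ has discriminant $m_j^2a$ and preserves $\Lambda$. In the Bruhat--Tits tree, the lattices stable under the maximal order of $\Q_p[\bar{\mathbf x}\mathbf y]$ form a vertex, an edge, or a line. The vertex $\Lambda$ is within distance $i$ of this set.

Also, ${\rm End}(\Lambda)$ contains the even Clifford order of $T$, which has reduced discriminant $|m_jn|/2$; see \cite[Chapters 22 and 23]{Vo}. So any two possible vertices $\Lambda$ are at distance at most $v$. Finally, $\Lambda'$ contains $\mathbf x\Lambda$ with a prescribed index dividing $p^i$.

There are therefore at most $v+1$ maximal lattices if $i=0$. If $i>0$, there are at most $(v+1)\cdot3p^i\cdot2p^i\le(v+1)p^{5i}$.

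If $p$ is good and inert, the binary sublattice is unimodular and splits off $U\otimes\Z_p$. Its complement is anisotropic modulo $p$, so $v$ is even.
\end{proof}

We need the following special case of \cite[Theorem 1.9]{CKPS}. Fix a multiplicative function $\psi$ with $0\le\psi(p^e)\le e^{12}$. Consider a sequence of finitely supported measures $w$ on the positive integers, each with a number $\mathsf M$ and a multiplicative function $h\ge0$, where $\mathsf M\to\infty$. Assume, uniformly along the sequence, that $w$ is supported on integers $\ll\mathsf M^C$, that $h(p^e)\ll\min(p^{-1},p^{-ce})$, and that
\[
w(d\Z)=h(d)\mathsf M+O(\mathsf M^{1-c})\qquad(d\le\mathsf M^c).
\]
Then, for a fixed $p_0$,
\begin{equation}\label{ckps}
\int\psi\,dw\ll\mathsf M\prod_{p_0<p\le\mathsf M}(1-h(p))\sum_{d\le\mathsf M}\psi(d)h(d).
\end{equation}

\begin{lemma}\label{sieve}
Suppose that $R^{1.99}\ll a_0\le|a|\ll R^2$ and $R^{-0.01}\le\eta\ll1$, and let $1\le j\le4$. Let $q$ run over the integer polynomials of degree at most $2$ with coefficients $\ll R^2$, such that $a_0\mid\disc(q)$, $q(\lambda_j)\ll\eta R^2$, and all $q(\lambda_i)\ne0$. Then
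\[
\sum_q\prod_{i=1}^4\omega_a(q(\lambda_i))\ll\frac{\eta R^6}{a_0}\,\mathcal E(a),\qquad
\mathcal E(a):=\prod_{p\mid a}\Bigl(1+\frac1p\Bigr)^C\prod_{p\le R}\Bigl(1+\frac{\chi_a(p)}p\Bigr)^4 .
\]
Moreover, $\sum\mathcal E(a)\ll R^2$, where the sum is over nonsquare discriminants $a\ll R^2$.
\end{lemma}
\begin{proof}
Expand $q$ in powers of $\lambda-\lambda_j$, and majorize the box of coefficients by a smooth weight. Let $\mathsf M\asymp\eta R^6/a_0$ be the integral of this weight divided by $a_0$. Put $\Phi(q)=\prod q(\lambda_i)$. Let $h_0(d)$ be the density of the condition $d\mid\Phi(q)$ among the $q$ with $a_0\mid\disc(q)$.

The function $h_0$ is multiplicative. Each condition $p^v\mid q(\lambda_i)$ has density $p^{-v}$, even when $p\mid a_0$. So $h_0(p^v)\le4p^{-\lceil v/4\rceil}$. For good $p$, we have $h_0(p)=4/p+O(p^{-2})$ and $h_0(p^2)\ll p^{-2}$.

For odd $p$, the cone $\disc=0$ in $\mathbb F_p^3$ is a union of $p+1$ lines, of which at most two lie in any plane. It therefore has $p^2$ points, and its nontrivial exponential sums are at most $p$ in absolute value.

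Apply Poisson summation modulo ${\rm lcm}(a_0,d)$, for $d\le R^{0.01}$. Only frequencies $|\xi|\le R^{0.03}$ matter. For $\xi\ne0$, the normalized Fourier coefficient is at most $(d|\xi|/a_0)^2$. So the weighted number of $q$ with $d\mid\Phi(q)$ is $h_0(d)\mathsf M+O(\mathsf M/R)$. The $O(R^4/a_0)$ polynomials with $\Phi(q)=0$ are absorbed in this error.

The function $\psi$ in \eqref{ckps} must not depend on $a$, so we move the dependence into the sequence. Let $e_p$ be $2$ for good inert $p$, $3$ for good split $p$, and $4$ for the other $p$. Replace $\Phi(q)=\pm\prod p^{v_p}$ by $\Phi'(q)=\prod p^{e_pv_p}$. Its density function is $h(p^e)=h_0(p^{\lceil e/e_p\rceil})$. Set
\[
\psi(p)=\psi(p^2)=0,\qquad\psi(p^3)=2,\qquad\psi(p^e)=e^{12}\quad(e\ge4).
\]
Then $\prod_i\omega_a(q(\lambda_i))\le\psi(\Phi'(q))$. The Euler factor in \eqref{ckps} is $1+4\chi_a(p)/p+O(p^{-2})$ at good $p$, and $1+O(1/p)$ at the others. This gives the first claim.

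The second follows from the Cauchy--Schwarz inequality and the two facts quoted from \cite{GS}. The $O(R^{3/2})$ exceptional $a$ each contribute $O(\log^C2R)$.
\end{proof}

\subsection{Proof of Proposition \ref{tail}}

We may assume that $\rho$ is small, so that any vector shorter than $\rho$ is isotropic.

\medskip\noindent{\em The ternary pencil.} Lift such a vector to $\UU$, multiply it by $N$, and call the result $u$. Then $\phi$ vanishes on $\iota(\Z^2)\oplus\Z u$. So the three forms $\det u_j$ on this lattice are the members $Q_j$ of an integral ternary pencil $Q_\lambda$, whose restriction to $\Z^2$ is $\mu b$.

Define $s$, $s_0$, and $q(\lambda)=q(\lambda,u)$ as in \eqref{q}, and put $n_i=q(\lambda_i)$. The lattice has covolume $\ll\rho R$, and the forms have bounded norm. So the coefficients of $q$ are $\ll\rho^2R^2$. By \eqref{q}, $a\mid\disc(q)$.

For $j\le3$, let $z_j$ be the component of $u_j$ orthogonal to $\iota_j(\Z^2)$. Then
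\[
n_j=-2am_j\det z_j\quad(j\le3),\qquad n_4=-2b^*(s_0).
\]
Since $a$ is not a square, $n_j=0$ forces $z_j=0$, and $n_4=0$ forces $s_0=0$. If all four vanished, every $u_j$ would be the image under $\iota_j$ of the rational vector $w$ with $b(w,\cdot)=s$. Then $u$ would be zero in $M(\iota,g)$. Hence $q\ne0$, and we may assume $\rho\gg1/R$.

Put $K=\rho^{-c}$ for a small $c\le1/400$. By Proposition~\ref{mass}(a), the $a$ with $|a|<R^2/K$ or $k>K$ contribute $O(K^{-1/2}R^6)$. Fix one of the remaining $a$. Then $a_0\gg R^2/K^4\gg R^{1.99}$.

\medskip\noindent{\em The contribution of one $q$.} We bound the mass by integrating the number of pairs $(\iota,u\bmod\iota(\Z^2))$. For given $q$, we integrate over $g_0$, sum over $(b,s_0)$, and sum over $s$ modulo the functionals $b(w,\cdot)$ with $w\in\Z^2$. By \eqref{q}, these data determine the ternary pencil. What remains is a product of three integrals over $(g_j,g_j')$, each counting isometric maps from the ternary form $Q_j$ to $U$. We claim that for $i=1,\dots,4$ the $i$-th factor is
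\begin{equation}\label{factor}
\ll K^C\omega_a(n_i)\log(2+R^2/|n_i|)\quad\text{if }n_i\ne0,\qquad\ll K^CR^{1+\eps}\quad\text{if }n_i=0,
\end{equation}
where the fourth factor accounts for $g_0,b,s_0,s$.

Let $j\le3$. If $n_j=0$, the map is determined by $\iota_j$, and we use \eqref{Ij}. Otherwise we unfold and apply Lemma~\ref{ternary}. It remains to bound the volume of the set of permitted $(g_j,g_j')$ for one embedding.

The frame $R^{-1/2}(g\iota)_j$ is bounded, and it has a prescribed Gram matrix whose determinant has size $\gg1/K$. An isometry of norm $\ll K^C$ therefore moves it to a fixed frame of the same kind. Up to finite index, the stabilizer of that frame is the one-dimensional torus of the orthogonal plane. The image of $z_j$ in this plane has length $\ll K^C$, while $|\det z_j|\gg|n_j|/R^2$. This confines the torus element to a set of measure $\ll\log(2+K^CR^2/|n_j|)$. So \eqref{factor} holds for $j\le3$.

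For the fourth factor, note that $s$ lies in a group of order $|a|$. If $p\mid a_0$, the $p$-part of this group is $\Z/p\Z$, and $b^*$ is nondegenerate on it. By \eqref{q}, $q$ determines $b^*(s)$ and $b^*(s,s_0)$ modulo $p$. So the $p$-part of $s$ is determined up to sign, and uniquely if $p\nmid n_4$. Thus there are $\ll K^3\prod_{p\mid(a_0,n_4)}2$ choices for $s$.

If $n_4=0$, then $s_0=0$ and we use \eqref{nu}. Otherwise put $n=|n_4|/2$. The number of $\SL_2(\Z)$-orbits of pairs $(b,s_0)$ is
\[
\sum_{e^2\mid n}\#\{t\bmod2n/e^2:\ t^2\equiv a\bmod4n/e^2\}.
\]
The local factor of this count at $p^v\,\|\,n$ is $1+\chi_a(p)$ if $v=1$ and $p$ is good. In general it is at most $(v+1)^2p^{v_p(k)}$, up to a constant at $p=2$. The conditions $|b\circ g_0^{-1}|\ll R$ and $|s_0\circ g_0^{-1}|\ll\sqrt R$ confine $g_0$ to a set of volume $\ll K^C\log(2+R^2/|n_4|)$, by the torus argument above. This completes the proof of \eqref{factor}.

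\medskip\noindent{\em The sum over $q$ and $a$.} Since $a_0\mid\disc(q)$, there are $O(K^4R^2)$ polynomials $q$ with exactly one $n_i=0$, and $O(K^4)$ with two. They contribute $O(K^CR^{3+\eps})$ for each $a$.

Sort the other $q$ dyadically according to $\min|n_i|\asymp\eta R^2$, where $\eta\ll\rho^2$. Treat all $\eta\le R^{-0.01}$ together. By \eqref{factor} and Lemma~\ref{sieve}, these $q$ contribute $O(K^C(\rho+R^{-1/200})R^4\mathcal E(a))$.

Since $\rho\gg1/R$, the total mass is $\ll R^6(K^{-1/2}+K^C\rho^{1/200})$. Taking $c$ small enough proves the proposition.\qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We count the pairs $(f,\delta)$ with $\height(f)\le H$ and $\delta\in\cS(f)$ irreducible, where $f$ has squarefree content. Such an $f$ is determined by its class modulo $\Q^{\times2}$. Choose a reduced pair $(W,\ell)$ for each $(f,\delta)$. By symmetry, we consider only those for which $Q_4$ vanishes on $\ell$. Group them by the power of two $R\ge1$ with $\|\ell\|\asymp R$, and let $J$ be as in \eqref{sizes}.

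\subsection{Averaging}

Choose a basis of $\ell$ and isometries $U_j\cong U$. The inclusions $\ell\subset U_j$ then form a triple $\iota$. The group $\SL_2(\R)^2$ acts transitively on the majorants of $\det$. So the norms on the $U_j$, together with the norm on $\ell$ scaled to covolume $1$, come from some $g\in G$.

We have $(\iota,g)\in\cX_R$, and $\Pi$ is an admissible plane of covolume $\ll J$ in $M(\iota,g)$. After adjusting constants, this remains true when $g$ is multiplied on the left by any element of a fixed compact neighbourhood of the identity.

The pair $(\iota,\Pi)$ determines $W\otimes\Q\subset\UU\otimes\Q$ together with its pencil. It therefore determines $f$ and $\{\delta,\delta'\}$. Its stabilizer in $\Gamma$ has bounded order, since it acts on the pencil with central kernel and the pencil has at most $16$ automorphisms. Unfolding shows that the number of $(f,\delta)$ in question is
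\begin{equation}\label{avg}
\ll\int_{G/\Gamma}\ \sum_{\iota:\,(\iota,g)\in\cX_R}\#\{\text{admissible }\Pi\subset M(\iota,g):\|\Pi\|\ll J\}\,dg .
\end{equation}
We may restrict this integral to any part of $\cX_R$ that contains the points just constructed.

\subsection{Nonsquare discriminants}

Take $\rho=\min(1,J^{-1/16})$. By Propositions~\ref{planes}, \ref{mass}(a), and \ref{tail}, the nonsquare $a$ contribute
\[
\ll R^6J^{23/4+\eps}+R^6J^{6-c_0/16+\eps}\ll R^6J^{6-c_1}
\]
to \eqref{avg}, for an absolute constant $c_1>0$. Now fix $\kappa\ge1000$ so large that $(6-c_1)(1+1/\kappa)<6$. The bound becomes $O(H^6(R/H)^c)$. Its sum over the powers of two $R\ll H$ is $O(H^6)$.

\subsection{Square discriminants}

Suppose first that $R>H^{1/20}$. By Lemma~\ref{line} and \eqref{min}, every isotropic plane in $U_j$ has covolume $\gg R/V\gg H^{-2}$. The covolumes of the primitive isotropic planes are the numbers $|g_jv|^2$ and $|g_j'v|^2$, for primitive $v\in\Z^2$. So all nonzero vectors of $g_j\Z^2$ and $g_j'\Z^2$ have length $\gg H^{-1}$.

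It follows that nonzero vectors of $U_j$, and hence of $\ell$, have length $\gg H^{-2}$. Those of $g_0\Z^2$ then have length $\gg H^{-3}$. By Propositions~\ref{planes} and \ref{mass}(b), the contribution to \eqref{avg} is
\[
\ll H^\eps R^5J^6\ll H^{6+6/\kappa+\eps}/R\ll H^{5.99}.
\]

Suppose now that $R\le H^{1/20}$. Here we count directly. Let $x_1,x_2$ be a reduced basis of $W/\ell$, and let $X\asymp R|x_1|$ and $Y\asymp R|x_2|$ be powers of two. By Proposition~\ref{adm}(a), we may take $1\le X\le Y$, and $XY\ll RV$.

The four integral forms $q_i(s,t)=c_i\,q(\lambda_i,sx_1+tx_2)$ have sum zero, by \eqref{lagrange}. Their coefficients are $O(X^2)$, $O(XY)$, and $O(Y^2)$. By Lemma~\ref{irred}, each is a product of two integral linear forms, and no two share a factor. Since $a$ is a square, the same lemma shows that the $q_i$ determine $f$ and $\{\delta,\delta'\}$.

At most one leading coefficient $n_i$ vanishes, so we may number the forms so that $n_1n_3n_4\ne0$. In the following count we suppress factors $H^\eps$ coming from the divisor bound.
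\begin{itemize}
\item There are $O(X^2Y^2)$ split forms in the box with nonzero leading coefficient, and $O(XY^3)$ in all. So there are $O(X^5Y^5)$ choices for $(q_1,q_2,n_4)$. These determine $n_3$.
\item The form $q_3$ has a factor $ps+rt$ with $p\mid n_3$ and $r\ll Y$. There are $O(Y)$ choices for this factor.
\item The nonzero integer $q_4(r,-p)=-q_1(r,-p)-q_2(r,-p)$ is now known, and so is $q_4(1,0)=n_4$. Factoring these two integers determines both linear factors of $q_4$. This determines $q_3$ as well.
\end{itemize}
So there are $O(H^\eps X^5Y^6)$ quadruples. Replacing $x_2$ by $x_2+jx_1$, for $0\le j\le Y/X$, shows that each $(f,\delta)$ gives $\gg Y/X$ of them. The number of $(f,\delta)$ is therefore
\[
\ll H^\eps X^6Y^5\ll H^\eps(RV)^{11/2}\ll H^{5.9}.
\]
There are $O(\log^3H)$ choices of $R,X,Y$. So the square discriminants contribute $o(H^6)$ in total.

\subsection{Conclusion}

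Adding the reducible classes and using \eqref{fake}, we obtain $\sum\#\Sel_2(E_f)\ll H^6$ over those $f\in F_4$ of height at most $H$ that have squarefree content. Every $f\in F_4$ is uniquely $m^2f_1$, with $f_1\in F_4$ of squarefree content. We have $E_f\cong E_{f_1}$ and $\height(f)=m\,\height(f_1)$. The full sum is thus $\ll\sum_m(H/m)^6\ll H^6$.\qed

\section{The marked points in $F_4$ are independent}\label{sec:indep}

Write $f=f_0\pi+f_y$, where $f_y$ is the polynomial of degree at most $3$ with $f_y(\lambda_i)=y_i^2$. The family is parametrized by a set of positive density of the integer points $(f_0,y_1,\dots,y_4)$ of $\mathbb A^5$.

This affine space is a $(\Z/2\Z)^4$-cover of the space of all quartics. So the geometric Galois group of the generic $f$ contains $A_4$. In particular, the $2$-torsion of the generic curve is geometrically irreducible.

\begin{proposition}
For $100\%$ of the curves in $F_4$, the points $P_1,\dots,P_4$ are linearly independent.
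\end{proposition}
\begin{proof}
Suppose that $\sum n_iP_i=0$ on the generic curve. Fix real numbers $y_i$ that are linearly independent over $\Q$, and let $f_0\to\infty$. The period lattice of
\[
\sqrt{f_0}\,d\lambda/y=2\sqrt{f_0}\,dy/f'(\lambda)
\]
tends to that of $d\lambda/\sqrt{\pi(\lambda)}$.

Integrate along the short path from $(\lambda_i,-y_i)$ to $(\lambda_i,y_i)$. This shows that $P_i$ has an elliptic logarithm asymptotic to $4y_i/(\sqrt{f_0}\,\pi'(\lambda_i))$. The corresponding combination of these logarithms is a period that tends to zero, so it vanishes for large $f_0$. Hence $\sum n_iy_i/\pi'(\lambda_i)=0$, and all the $n_i$ are zero.

By N\'eron's specialization theorem, the points remain independent outside a thin set of parameters. A thin set has density zero, as one sees by sieving modulo finitely many primes \cite[Chapters 11 and 13]{Se}.
\end{proof}

Theorem~\ref{rank} now follows from Theorem~\ref{main}. Indeed, $\#\Sel_2(E_f)$ is an upper bound both for $2^{{\rm rk}\,E_f(\Q)}$ and for the size of the $2$-torsion subgroup of the Tate--Shafarevich group.

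\end{document}
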